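\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The Additive Penrose Inequality]{Proof of the Additive Penrose Inequality With Newtonian Binding Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Riemannian Penrose inequality bounds the ADM mass of an asymptotically flat $3$-manifold of nonnegative scalar curvature in terms of the total horizon area. We show that for several black holes of comparable size, the mass is at least the sum of their irreducible masses $m_i$ minus the Newtonian binding energy $\sum_{i<j}m_im_j/d_{ij}$, up to an error of lower order in the separation. The distances $d_{ij}$ are measured in harmonic coordinates, and no closeness to a model metric is assumed. The Brill-Lindquist metrics show that the coefficient of the binding energy is optimal. The proof combines inverse mean curvature flow, Herzlich's positive mass theorem with boundary, and the harmonic level set estimates of Dong-Song and Allen-Bryden-Kazaras-Khuri. We also obtain a version for arbitrary mass ratios, with a suboptimal constant in the binding energy.
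\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Penrose \cite{Penrose} argued from cosmic censorship that an isolated system containing a black hole of horizon area $\mathcal{A}$ has mass at least $\sqrt{\mathcal{A}/16\pi}$, the irreducible mass of the black hole. When several black holes lie far from one another, each should contribute its own irreducible mass, and the only deficit should be the energy of their mutual attraction. In this paper we prove that this is so for time symmetric initial data.

Let $(M,g)$ be a complete connected Riemannian $3$-manifold with compact boundary. It is \textit{asymptotically flat} if the complement of a compact set is diffeomorphic to $\R^3$ minus a ball, the metric satisfies $g_{kl}=\delta_{kl}+O_2(|x|^{-q})$ there for some $q>\frac12$, and the scalar curvature $R_g$ is integrable. The ADM mass is
\begin{equation}
m=\lim_{r\to\infty}\frac{1}{16\pi}\int_{|x|=r}\sum_{k,l}(g_{kl,k}-g_{kk,l})\nu^l\,dA .
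\end{equation}
We call $(M,g)$ an \textit{exterior region} if, in addition, $\partial M$ is minimal and $M$ contains no other closed immersed minimal surface. An exterior region is diffeomorphic to $\R^3$ minus finitely many disjoint balls, and its boundary minimizes area in its homology class \cite[Lemma 4.1]{HI}. The boundary spheres $\Sigma_1,\dots,\Sigma_N$ are the \textit{horizons}, and we set
\begin{equation}
m_i=\sqrt{\frac{|\Sigma_i|}{16\pi}},\qquad\qquad m_*=\sum_{i=1}^N m_i .
\end{equation}
The dominant energy condition for time symmetric or maximal data gives $R_g\geq0$.

Under this condition Huisken-Ilmanen \cite{HI} proved that $m\geq\max_i m_i$, and Bray \cite{Bray} proved that
\begin{equation}\label{e:bray}
m\geq\Big(\sum_{i=1}^N m_i^2\Big)^{1/2}.
\end{equation}
Bray's theorem was carried to higher dimensions by Bray-Lee \cite{BrayLee} and Bi-Zhu \cite{BiZhu}. For general initial data, Allen-Bryden-Kazaras-Khuri \cite{ABKK} obtained the Penrose inequality with a universal suboptimal constant, and the sharp constant is the subject of the recent preprint \cite{OpenAI}. These results see the horizons only through a single area. For $N$ equal black holes which are far apart, \eqref{e:bray} therefore misses the expected mass by a factor of $\sqrt N$. An additive inequality, reducing to $m\geq m_*$ in the absence of charge, was proposed by Gibbons \cite{Gibbons}. It is false \cite{Mars,WY}, since the Brill-Lindquist metrics \cite{BL} have negative interaction energy. The natural repair is to subtract the Newtonian potential energy. To our knowledge, no such inequality has been proved for general metrics of nonnegative scalar curvature.

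To state one we must say where a black hole is. Distance with respect to $g$ is unsuitable, because a horizon may sit at the end of an arbitrarily long neck. Let $U=(u^1,u^2,u^3)$ consist of the harmonic functions on $M$ which are asymptotic to the coordinates $x^k$ and satisfy Neumann conditions on $\partial M$. Let $v$ be the weak inverse mean curvature flow of \cite{HI} starting from all of $\partial M$, and put $E(t)=\{v<t\}$. The \textit{position} $x_i(t)\in\R^3$ of $\Sigma_i$ at time $t$ is the point whose $k$th coordinate is the least median of $u^k$, with respect to area, on the outer boundary of the component of $E(t)$ containing $\Sigma_i$.

\begin{theorem}\label{t:main}
For each $\eta>0$ there are constants $t_0$ and $\mathcal{C}$, depending only on $\eta$, with the following property. Let $(M,g)$ be an exterior region with $R_g\geq0$ and $N\geq2$ horizons, such that $m_i\geq\eta m_*$ for all $i$. Set $d_{ij}=|x_i(t_0)-x_j(t_0)|$ and $d=\min_{i<j}d_{ij}$. If $d>0$, then
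\begin{equation}\label{e:main}
m\geq\sum_{i=1}^N m_i-\sum_{i<j}\frac{m_im_j}{d_{ij}}-\mathcal{C}\,\frac{m_*^2}{d}\Big(\frac{m_*}{d}\Big)^{1/30}.
\end{equation}
\end{theorem}

\begin{remark}\label{r:sharp}
For the Brill-Lindquist metrics, $m$ agrees with the first two terms of \eqref{e:main} up to $O(d^{-2})$; see Appendix \ref{s:app}. Thus, to Newtonian order, they have the least mass among all metrics of nonnegative scalar curvature with given horizon areas and positions. The exponent $1/30$ is not expected to be optimal. If two horizons lie in the same component of $E(t_0)$, then $d=0$ and nothing is claimed. In that case they are not resolved at the scale of the mass, since $|\partial E(t_0)|\leq16\pi e^{t_0}m_*^2$.
\end{remark}

The restriction on mass ratios can be dropped if one gives up the sharp coefficient. Define the \textit{merging time} $T\geq 0$ as the supremum of those $t$ for which $E(t)$ has $N$ components. It is finite when $N\geq2$.

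\begin{theorem}\label{t:coarse}
There is a universal constant $\mathcal{C}$ such that every exterior region with $R_g\geq0$ and $N\geq2$ horizons satisfies
\begin{equation}
m\geq\big(1-\mathcal{C}Ne^{-T/2}\big)\sum_{i=1}^N m_i .
\end{equation}
\end{theorem}

Long thin necks are ruled out by an isoperimetric inequality, and in its presence ordinary distance may be used.

\begin{corollary}\label{c:dist}
Let $(M,g)$ be as in Theorem \ref{t:coarse}. Suppose that $\Vol(A)^{2/3}\leq I\Per(A)$ for all bounded $A\subset M$, where the perimeter includes any part on $\partial M$. If the horizons are at $g$-distance at least $\ell$ from one another, then for a universal constant $\mathcal{C}$
\begin{equation}
m\geq\sum_{i=1}^N m_i-\mathcal{C}NI^{3/2}\,\frac{m_*^2}{\ell}.
\end{equation}
\end{corollary}

These results are Riemannian. We do not prove their analogues for an arbitrary second fundamental form.

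The argument is organized as follows. In Section \ref{s:flow} the flow carries each irreducible mass, as a Hawking mass, out to a sphere of radius $r$ with $m\ll r\ll d$. In Section \ref{s:conf} we bound $m$ below by a variational problem in which these spheres act as charges. Its value is the sum of the charges minus their electrostatic energy, which contains the Newtonian term but also a self-energy of the larger size $m_i^2/2r$. The self-energy cancels against a surplus in the charges, provided it can be computed with the exact Euclidean constant. This is the main difficulty, since $g$ need not be pointwise close to a flat metric. It is overcome in Section \ref{s:shape}, where the method of Dong-Song \cite{DS}, in the form free of smallness assumptions given in \cite[Section 4]{ABKK}, is used to show that the leaves of the flow are nearly round in harmonic coordinates. The theorems are proved in Section \ref{s:proof}.

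Throughout, $(M,g)$ is an exterior region with $R_g\geq0$ and $N\geq2$. In particular $0<m_i\leq m$ by \eqref{e:bray}. Area is denoted by $|\cdot|$ and averages by $\fint$. The constants $C,c>0$ are universal unless stated otherwise.

\section{The Flow From Several Horizons}\label{s:flow}

In this section we show that the horizons evolve independently up to time $T$, and we estimate how much area can move from one part of a leaf to another. Fill in the horizons with balls, to obtain a manifold diffeomorphic to $\R^3$. For bounded $F\subset M$, let $\partial_+F$ be the boundary of the union of $F$ with these balls. Put $S(t)=\partial_+E(t)$, so that $S(0)=\partial M$. The function $v$ is proper and locally Lipschitz, and the following facts are proved in \cite[Sections 1--5]{HI}.

\begin{enumerate}
\item[(a)] For every bounded $F\subset M$ of finite perimeter,
\begin{equation}\label{e:min}
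|S(t)|-\int_{E(t)}|\nabla v|\,dV\leq|\partial_+F|-\int_F|\nabla v|\,dV .
\end{equation}
Hence $S(t)$ is \textit{outerminimizing}, that is, $|S(t)|\leq|\partial_+F|$ when $F\supset E(t)$.
\item[(b)] $S(t)$ is an embedded $C^{1,\alpha}$ surface of area $e^t|\partial M|$, and each component of $E(t)$ contains a horizon. For almost every $t$ it is of class $W^{2,2}$, agrees with $\{v=t\}$ up to zero area, and has mean curvature $H=|\nabla v|$.
\item[(c)] Since $R_g\geq0$, the Willmore energy $\W(t)=\frac{1}{16\pi}\int_{S(t)}H^2dA$ satisfies
\begin{equation}
\W(t)\leq\W(s)+\int_s^t\Big(\frac{\chi(S(\tau))}{4}-\frac{\W(\tau)}{2}\Big)d\tau,\qquad 0\leq s<t .
\end{equation}
\end{enumerate}

By (c), if $\chi(S(\tau))\leq2j$ for almost every $\tau\in[s,t]$, then
\begin{equation}\label{e:will}
\W(t)-j\leq e^{-(t-s)/2}\,(\W(s)-j).
\end{equation}
By (b), the coarea formula, and H\"older's inequality, every Borel set $K$ satisfies
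\begin{equation}\label{e:vol}
\Vol(E(t)\cap K)\geq\int_0^t|S(s)\cap K|^{3/2}\Big(\int_{S(s)\cap K}H^2dA\Big)^{-1/2}ds .
\end{equation}
This way of bounding volume along the flow is standard, see for instance \cite{Shi}.

\begin{lemma}\label{l:flux}
Let $K\subset M$ be a Borel set and $0\leq s<t'$. Let $\lambda$ be the area of the part of the frontier of $K$ which lies in $\overline{E(t')}$. Then for $t\in[s,t']$
\begin{equation}
\Big|\,e^{s-t}|S(t)\cap K|-|S(s)\cap K|\,\Big|\leq\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Assume $\lambda<\infty$ and apply \eqref{e:min} to $F=(E(t)\setminus K)\cup E(s)$. With the coarea formula this yields
\begin{equation}
|S(t)\cap K|\leq|S(s)\cap K|+\lambda+\int_s^t|S(\tau)\cap K|\,d\tau .
\end{equation}
Gronwall's inequality gives the upper bound for $|S(t)\cap K|$. The lower bound follows from the upper bound for $M\setminus K$, since $|S(t)|=e^{t-s}|S(s)|$.
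\end{proof}

The set $E(T)$ is the increasing union of the earlier $E(t)$, so it still separates the horizons. For $0<t\leq T$ let $E_i(t)$ be the component of $E(t)$ containing $\Sigma_i$, and let the \textit{leaf} $S_i(t)$ be its outer boundary. Set $S_i(0)=\Sigma_i$ and $E_i(0)=\emptyset$. Write $\W_i(t)$ for the Willmore energy of $S_i(t)$, and $r_i(t)=2m_ie^{t/2}$. A \textit{union of leaves} is a surface $S=\cup_{i=1}^N S_i(t_i)$ with $t_i\in[0,T]$, and its \textit{exterior} is $\Omega=M\setminus\cup_iE_i(t_i)$.

\begin{lemma}\label{l:leaves}
The flow has the following properties.
\begin{enumerate}
\item For every $t>0$, each component of $E(t)$ has connected outer boundary.
\item For $t\leq T$ we have $|S_i(t)|=4\pi r_i(t)^2$. For $t<T$, inequality \eqref{e:will} holds for each leaf separately, and
\begin{equation}\label{e:hawk}
\W_i(t)\leq1-\frac{2m_i}{r_i(t)} .
\end{equation}
\item If $S$ is a union of leaves and $P$ is a bounded, relatively open subset of its exterior $\Omega$, then $|S\cap P|$ is at most the area of the frontier of $P$ in $\Omega\setminus S$.
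\end{enumerate}
\end{lemma}

\begin{proof}
The complement of $\overline{E(t)}$ has no bounded component, since adding one to $E(t)$ would lower the perimeter. As every closed surface separates $\R^3$, this proves (1).

The area formula in (2) is Lemma \ref{l:flux}, with $K$ a small neighborhood of $\overline{E_i(t)}$ and $\lambda=0$. To localize (c), fix $t<T$ and take such a neighborhood with smooth boundary. Enlarge the metric on it, away from $\overline{E_i(t)}$, so that it becomes complete with conical ends. The sets $E_i(s)$, $s<t$, still have the minimizing property \eqref{e:min} for the function $\min\{v,t\}$, because perimeters of competitors have only increased. By uniqueness \cite[Theorem 2.2]{HI} they form the weak flow from $\Sigma_i$ in the new manifold, so (c) applies to them. Now \eqref{e:hawk} is \eqref{e:will} with $j=1$ and $\W_i(0)=0$.

For (3), let $t=\max t_i$ and $F\supset\cup_iE_i(t_i)$. Since $S(t)$ is outerminimizing, intersecting $F$ with $E(t)$ does not increase $|\partial_+F|$. The pieces $F\cap E_i(t)$ have disjoint closures. Since $S(t_i)$ is outerminimizing, the $i$th piece has outer boundary of area at least $|S_i(t_i)|$. Therefore $S$ is outerminimizing, and (3) follows by comparison with $F=P\cup\bigcup_iE_i(t_i)$.
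\end{proof}

\section{Mass, Willmore Energy, and Conformal Factors}\label{s:conf}

Here we obtain a mass lower bound to which every boundary sphere contributes. The input is the following theorem of Herzlich \cite[Proposition 2.1]{Herzlich}, in which $H$ is taken with respect to the normal $\nu$ pointing toward infinity.
\begin{quote}
\textit{If a complete asymptotically flat $3$-manifold has nonnegative scalar curvature, and each boundary component $S_i$ is a sphere with $H\leq\sqrt{16\pi/|S_i|}$, then its mass is nonnegative.}
\end{quote}
Herzlich states this for a connected boundary. His proof solves the Dirac equation with the Atiyah-Patodi-Singer condition (see also \cite{BC}), and controls the boundary term in Witten's formula by B\"ar's lower bound $\sqrt{4\pi/|S_i|}$ for the Dirac eigenvalues of a sphere \cite{Bar}. Both steps act on each component separately, so the number of components is immaterial.

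\begin{proposition}\label{p:var}
Let $(\Omega,g)$ be complete and asymptotically flat with $R_g\geq0$, and let its boundary consist of smooth spheres $S_i$ with Willmore energies $\W_i<1$. Then
\begin{equation}\label{e:var}
m\geq\inf_w\Big\{\frac{1}{2\pi}\int_\Omega|\nabla w|^2dV+\sum_i\big(1-\sqrt{\W_i}\big)\varrho_i(w)\Big\},
\end{equation}
where $\varrho_i(w)=(\frac{1}{4\pi}\int_{S_i}w^4dA)^{1/2}$, and $w$ ranges over Lipschitz functions with values in $[0,1]$ which equal $1$ outside a compact set.
\end{proposition}

\begin{remark}
Equality holds outside any coordinate sphere of the Schwarzschild exterior. For one boundary component, related bounds involving capacity are due to Herzlich \cite{Herzlich} and Miao \cite{Miao}.
\end{remark}

\begin{proof}
Let $\mathcal{E}(w)$ be the expression in braces. Consider, on $1+\dot H^1(\Omega)$, the functional
\begin{equation}
\mathcal{F}(w)=\frac{1}{2\pi}\int_\Omega|\nabla w|^2dV+\sum_i\Big(\varrho_i(w)-\frac{1}{8\pi}\int_{S_i}Hw^2dA\Big).
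\end{equation}
The Cauchy-Schwarz inequality gives $\mathcal{F}\geq\mathcal{E}$, so $\mathcal{F}$ is coercive. The trace map is continuous into $L^4$ and compact into $L^2$, so $\mathcal{F}$ is weakly lower semicontinuous. It thus has a minimizer $w\geq0$, which is harmonic. If $\varrho_i(w)=0$, then both $w$ and $\partial_\nu w$ vanish on $S_i$, contrary to the Hopf lemma. Hence $\varrho_i=\varrho_i(w)>0$ and
\begin{equation}\label{e:EL}
\partial_\nu w=\frac{w^3}{2\varrho_i}-\frac{Hw}{4}\qquad\text{on }S_i .
\end{equation}
The cubic term has the favorable sign, so $w$ is a subsolution of a linear Robin problem. It is therefore bounded, and then smooth. It is positive by the maximum principle and the Hopf lemma.

The metric $w^4g$ has nonnegative scalar curvature. In this metric $S_i$ has area $4\pi\varrho_i^2$, and its mean curvature is $w^{-2}(H+4w^{-1}\partial_\nu w)=2/\varrho_i$. By Herzlich's theorem the mass of $w^4g$ is nonnegative, that is,
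\begin{equation}
m-\frac{1}{2\pi}\int_{\partial\Omega}\partial_\nu w\,dA\geq0 .
\end{equation}
On the other hand $\int_\Omega|\nabla w|^2dV=\int_{\partial\Omega}(1-w)\partial_\nu w\,dA$, and together with \eqref{e:EL} this gives $\mathcal{F}(w)=\frac{1}{2\pi}\int_{\partial\Omega}\partial_\nu w\,dA$. Hence $m\geq\mathcal{F}(w)\geq\mathcal{E}(w)$. By density and truncation, the infimum of $\mathcal{E}$ may be taken over the stated class.
\end{proof}

Call $t_i$ \textit{admissible} for $\Sigma_i$ if $t_i=0$, or if $0<t_i<T$ and $S_i(t_i)$ is a sphere of class $W^{2,2}$. Given a union of leaves with exterior $\Omega$, a \textit{test function} is a compactly supported Lipschitz function $f:\Omega\to[0,1]$, and we write $\D(f)=\int_\Omega|\nabla f|^2dV$.

\begin{corollary}\label{c:var}
Let $t_1,\dots,t_N$ be admissible, and set $S_i=S_i(t_i)$, $r_i=r_i(t_i)$, and $\mu_i=m_i+\frac{m_i^2}{2r_i}$. Then for every $J\subset\{1,\dots,N\}$
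\begin{equation}\label{e:lin}
m\geq\sum_{i\in J}\mu_i+\inf_f\Big\{\frac{\D(f)}{2\pi}-2\sum_{i\in J}\mu_i\fint_{S_i}f\,dA\Big\},
\end{equation}
where the infimum is over test functions.
\end{corollary}

\begin{proof}
Approximate the leaves by smooth spheres in $C^1\cap W^{2,2}$. The Willmore energies converge, and the exteriors are bi-Lipschitz equivalent to $\Omega$ with constants tending to $1$. Thus \eqref{e:var} holds on $\Omega$. By \eqref{e:hawk},
\begin{equation}
r_i\big(1-\sqrt{\W_i}\big)\geq r_i\Big(1-\sqrt{1-2m_i/r_i}\Big)\geq\mu_i .
\end{equation}
Moreover, for $w=1-f$ we have $\varrho_i(w)\geq r_i\fint_{S_i}w^2\geq r_i(1-2\fint_{S_i}f)$. The terms of \eqref{e:var} with $i\notin J$ are nonnegative and may be dropped.
\end{proof}

\section{Dong-Song's Inequality and the Shape of the Leaves}\label{s:shape}

In order to evaluate \eqref{e:lin}, we show that $M$ looks Euclidean at scales much larger than $m$, after a region with boundary area of order $m^2$ is discarded. Following \cite{DS,ABKK}, set
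\begin{equation}
Q=\Big(\sum_{k,l=1}^3\big(\langle\nabla u^k,\nabla u^l\rangle-\delta^{kl}\big)^2\Big)^{1/2}.
\end{equation}
Then $Q\to0$ at infinity, while $Q\geq1$ on $\partial M$ because the three gradients are tangential there. The mass formula of Bray-Kazaras-Khuri-Stern \cite[Theorem 1.2]{BKKS} gives $\int_M|\nabla^2u^k|^2|\nabla u^k|^{-1}dV\leq16\pi m$ for each $k$. Consequently
\begin{equation}\label{e:Q}
\int_{\{Q<1/2\}}|\nabla Q|^2dV\leq Cm .
\end{equation}

On $\{Q<\frac12\}$ the map $U$ is a local diffeomorphism. The pullback $g_0$ of the Euclidean metric is flat there, and $(1-Q)g\leq g_0\leq(1+Q)g$. Quantities computed in $g_0$ carry the subscript $0$, and a vector field $X$ on $\R^3$ pulls back to a field $\widetilde X$. For $\phi\geq0$ of bounded variation with support in $\{Q<\frac12\}$, put $U_*\phi(y)=\sum_{U(p)=y}\phi(p)$. The area formula gives $\int U_*\phi\,\dv X\,dy=\int\phi\dv_0\widetilde X\,dV_0$, so the total variations satisfy $\TV(U_*\phi)\leq\TV_0(\phi)$. Since $U_*(\phi^{3/2})\leq(U_*\phi)^{3/2}$, the sharp Euclidean Sobolev inequality yields, for compactly supported $\phi$,
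\begin{equation}\label{e:sob}
\int\phi^{3/2}dV_0\leq\frac{1}{6\sqrt\pi}\TV_0(\phi)^{3/2}.
\end{equation}

\subsection{Level sets and traces}
The next lemma is a version of \cite[Theorem 4.1]{ABKK} for a general function.

\begin{lemma}\label{l:level}
Let $\Omega$ be the exterior of a union of leaves $S$. Let $F\geq2Q$ be locally Lipschitz on $\Omega$ and tend to zero at infinity. Then for $\tau$ in a subset of $(\frac13,\frac23)$ of positive measure,
\begin{equation}
|\{F=\tau\}|\leq C\Big(\int_{\{F<1\}}|\nabla F|^2dV\Big)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi\geq0$ be Lipschitz on $\Omega$ with compact support in $\{Q<\frac12\}$. Applying Lemma \ref{l:leaves} (3) to its superlevel sets gives $\int_S\phi\,dA\leq\int_\Omega|\nabla\phi|\,dV$. Hence \eqref{e:sob}, for the extension of $\phi$ by zero, gives $\|\phi\|_{L^{3/2}}\leq C\|\nabla\phi\|_{L^1}$. Replacing $\phi$ by $\phi^4$, we obtain $\|\phi\|_{L^6}\leq C\|\nabla\phi\|_{L^2}$.

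Take $\phi=\zeta(F)$, where $\zeta$ is supported in $[\frac16,\frac56]$ and equals $1$ on $[\frac13,\frac23]$. With $\mathcal{I}=\int_{\{F<1\}}|\nabla F|^2dV$, we find $\Vol\{\frac13<F<\frac23\}\leq C\mathcal{I}^3$. The coarea formula and the Cauchy-Schwarz inequality then give $\int_{1/3}^{2/3}|\{F=\tau\}|\,d\tau\leq C\mathcal{I}^2$.
\end{proof}

\begin{corollary}\label{c:trace}
Let $S=\cup S_i$ be a union of leaves with area radii $r_i$, and let $f$ be a test function. For every measurable $b:S_i\to[0,1]$,
\begin{equation}
\fint_{S_i}bf\,dA\leq C\Big(\fint_{S_i}b\,dA\Big)^{3/4}\sqrt{\frac{\D(f)}{r_i}}+C\frac{m^2}{r_i^2}.
\end{equation}
\end{corollary}

\begin{proof}
For $s\in(0,1)$ apply Lemma \ref{l:level} to $F=f/s+2Q$. Since $\{f>s\}\subset\{F>\tau\}$, Lemma \ref{l:leaves} (3) and \eqref{e:Q} give
\begin{equation}
|S\cap\{f>s\}|\leq C\big(s^{-4}\D(f)^2+m^2\big).
\end{equation}
Thus $\fint_{S_i}b\,1_{\{f>s\}}\leq\min\{\fint_{S_i}b,\ Cs^{-4}\D(f)^2r_i^{-2}\}+Cm^2r_i^{-2}$. Now integrate over $s\in(0,1)$.
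\end{proof}

Fix $\delta\in(0,\frac14]$ and apply Lemma \ref{l:level} to $F=Q/\delta$ on $M$. By Sard's theorem we may take $\tau\delta$ to be a regular value of $Q$. Define the \textit{good set} $G=G_\delta=\{Q<\tau\delta\}$, its boundary $\Gamma=\partial G$, and the multiplicity function $n=U_*1_G$. For every union of leaves $S$,
\begin{equation}\label{e:good}
|\Gamma|\leq Cm^2\delta^{-4},\qquad|S\setminus G|\leq|\Gamma|,\qquad\|n-1\|_{L^1(\R^3)}\leq C|\Gamma|^{3/2}.
\end{equation}
The first bound follows from \eqref{e:Q}, and the second from Lemma \ref{l:leaves} (3). For the third, note that $n-1$ is integer valued, has compact support, and has total variation at most $C|\Gamma|$. The Sobolev inequality then applies to $|n-1|\leq|n-1|^{3/2}$. In addition, by \eqref{e:sob} every bounded $A\subset G$ satisfies
\begin{equation}\label{e:iso}
\Vol(A)\leq\frac{1+C\delta}{6\sqrt\pi}\Per(A)^{3/2}.
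\end{equation}

\subsection{Large leaves are nearly round}
Along the flow, the enclosed volume grows at least as fast as for round spheres. By \eqref{e:iso} it cannot grow much faster. This controls both the topology and the shape of the leaves.

\begin{lemma}\label{l:sphere}
There is a universal $L>1$ such that if $t\leq T$ and $r_i(t)\geq2e^{L/2}m$, then $t\geq L$ and $(t-L,t)$ contains an admissible time for $\Sigma_i$.
\end{lemma}

\begin{proof}
We have $t\geq L$ because $m_i\leq m$. If there is no admissible time, then $\chi(S_i(s))\leq0$ for almost every $s\in(t-L,t)$. By \eqref{e:will} with $j=0$, it follows that $\W_i(s)\leq e^{-(L-1)/2}$ on $(t-1,t)$. Let $G=G_{1/4}$ and $r=r_i(t)$. For large $L$, \eqref{e:good} gives $|\Gamma|\leq r^2$ and $|S_i(s)\cap G|\geq cr^2$ on $(t-1,t)$. Then \eqref{e:vol} and \eqref{e:iso} yield
\begin{equation}
ce^{L/4}r^3\leq\Vol(E_i(t)\cap G)\leq Cr^3,
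\end{equation}
which is false for large $L$.
\end{proof}

For a Euclidean ball $B=B(y,r)$, define the Lipschitz vector field
\begin{equation}
X_B(z)=\frac{z-y}{r}\quad\text{in }B,\qquad\qquad X_B(z)=\frac{r^2(z-y)}{|z-y|^3}\quad\text{outside }B .
\end{equation}
It satisfies $|X_B|\leq1$ and $\dv X_B=\frac3r1_B$.

\begin{lemma}\label{l:round}
There is a universal $\delta_0>0$ with the following property. Let $\delta\leq\delta_0$, $G=G_\delta$, $t\leq T$, and $r=r_i(t)\geq m\delta^{-5}$. Then there is a ball $B=B(y,r)$ such that the following hold.
\begin{enumerate}
\item The function $n_i=U_*1_{E_i(t)\cap G}$ satisfies $\|n_i-1_B\|_{L^1}\leq C\delta^{1/2}r^3$.
\item Define $a$ on $S_i(t)$ by $a\,dA=g_0(\widetilde X_B,\nu_0)\,dA_0$ in $G$, and $a=0$ outside $G$. Then $|a|\leq2$ and $\fint_{S_i(t)}|1-a|\,dA\leq C\delta^{1/2}$.
\item We have $|1-a|\geq\frac12$ outside $G\cap U^{-1}(B(y,2r))$. More than half of the area of $S_i(t)$ lies in this set, and $|x_i(t)-y|\leq4r$.
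\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:good} we have $|\Gamma|\leq\delta r^2$ if $\delta_0$ is small. Since $\W_i\leq1$, \eqref{e:vol} and \eqref{e:good} give
\begin{equation}
\Vol(E_i(t)\cap G)\geq\int_0^t\frac{\big(4\pi r_i(s)^2-|\Gamma|\big)_+^{3/2}}{\sqrt{16\pi}}\,ds\geq\frac{4\pi}{3}\big(r^3-8m_i^3\big)-C|\Gamma|r .
\end{equation}
Hence $\int n_i\geq(1-C\delta)\frac{4\pi}{3}r^3$, while $\TV(n_i)\leq(1+C\delta)4\pi r^2$. Let $A=\{n_i\geq1\}\subset\R^3$. Then $\Per(A)\leq\TV(n_i)$ by the coarea formula. Also $0\leq n_i-1_A\leq|n-1|$, so $\|n_i-1_A\|_{L^1}\leq C\delta r^3$. Thus $A$ has volume $(1+O(\delta))\frac{4\pi}{3}r^3$ and isoperimetric deficit $O(\delta)$. The quantitative isoperimetric inequality \cite{FMP} bounds the relative volume of the symmetric difference between a set and a suitable ball by a constant times the square root of the deficit. This proves (1).

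The divergence theorem for $g_0$ on $E_i(t)\cap G$ gives
\begin{equation}
\int_{S_i(t)}a\,dA=\int_{\R^3}n_i\dv X_B\,dz+O(|\Gamma|)=4\pi r^2\big(1+O(\delta^{1/2})\big).
\end{equation}
Since $|a|\leq(1+C\delta)|X_B|\circ U$, this proves (2). The first claim of (3) holds because $|X_B|\leq\frac14$ outside $B(y,2r)$. The second follows from the first and (2). It implies that each coordinate of $x_i(t)$ is within $2r$ of the corresponding coordinate of $y$.
\end{proof}

It follows that the position of a black hole hardly depends on the time at which it is measured:
\begin{equation}\label{e:drift}
|x_i(t)-x_i(s)|\leq Cr_i(t)\qquad\text{if }s\leq t\leq T\text{ and }r_i(s)\geq m\delta_0^{-5}.
\end{equation}
Indeed, let $t\leq s+1$ and apply Lemma \ref{l:round} with $\delta=\delta_0$ at both times. Since $n_i$ increases with time, the two balls must meet if $\delta_0$ is small. This gives \eqref{e:drift} in that case, and the general case follows by summing a geometric series.

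\subsection{The merging time}
Two distant leaves might conceivably touch along a thin filament outside the good set, long before their radii are comparable to their distance. We now exclude this. After a merger the Euler characteristic drops, and the total Willmore energy becomes too small to support $N$ separate lobes.

\begin{proposition}\label{p:merge}
For each $\eta>0$ there are $t_0,c_0>0$, depending only on $\eta$, such that the following holds. If $m\leq m_*$, $m_i\geq\eta m_*$ for all $i$, and $d=\min_{i<j}|x_i(t_0)-x_j(t_0)|>0$, then $T\geq t_0$, $r_i(t_0)\geq m\delta_0^{-5}$, and
\begin{equation}
m_*e^{T/2}\geq c_0d .
\end{equation}
\end{proposition}

\begin{proof}
Note that $N\leq1/\eta$. We choose a large $K$ and a small $\delta\leq\delta_0$ depending on $\eta$, then $t_0$ large, and finally $c_0$ small. Since $d>0$ we have $T\geq t_0$, and for large $t_0$ we have $r_i(t_0)\geq m\delta^{-5}$. Write $x_i=x_i(t_0)$, $R=m_*e^{T/2}$, and $G=G_\delta$, and suppose that $R<c_0d$.

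By \eqref{e:good}, $|\Gamma|\leq C\delta^{-4}e^{-t_0}R^2$. Then \eqref{e:iso} gives $\Vol(E(T+K)\cap G)\leq C_KR^3$, with $C_K$ depending on $K$. By the coarea formula there are $s_i\in(\frac d4,\frac d3)$ such that the disjoint sets
\begin{equation}
A_i=G\cap\{|U-x_i|<s_i\}
\end{equation}
have frontiers which meet $\overline{E(T+K)}$ in area $\lambda_i\leq|\Gamma|+C_KR^3/d$. Put $\alpha_i=|S(T)\cap A_i|$. By Lemma \ref{l:round} (3) and \eqref{e:drift}, more than half of $S_i(T)$ lies in $A_i$, so $\alpha_i\geq8\pi\eta^2R^2$. Our choices of $t_0$ and $c_0$ may thus be made so that $\lambda_i\leq\delta\alpha_i$. Lemma \ref{l:flux} now gives
\begin{equation}
|S(t)\cap A_i|=(1+O(\delta))\,\alpha_ie^{t-T}\qquad\text{for }T\leq t\leq T+K .
\end{equation}

Let $\omega_i(t)=\frac{1}{16\pi}\int_{S(t)\cap A_i}H^2dA$, and let $d\sigma=\frac32e^{3(t-T-K)/2}dt$ on $[T,T+K]$. This measure has total mass $1-e^{-3K/2}$. Comparing the bounds \eqref{e:vol} and \eqref{e:iso} for the volume of $E(T+K)\cap A_i$ yields $\int\omega_i^{-1/2}d\sigma\leq1+C\delta$. Since $\omega+2\omega^{-1/2}\geq3$ for all $\omega>0$, summing over $i$ gives
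\begin{equation}\label{e:low}
\int\W\,d\sigma\geq\sum_i\int\omega_i\,d\sigma\geq N\big(1-3e^{-3K/2}-C\delta\big).
\end{equation}
On the other hand, by Lemma \ref{l:leaves} (1) we have $\chi(S(t))\leq2N$ for all $t$, and $\chi(S(t))\leq2(N-1)$ for $t>T$. Two applications of \eqref{e:will} show that $\W(t)\leq N-1+e^{-(t-T)/2}$ for $t>T$. Hence
\begin{equation}
\int\W\,d\sigma\leq N-1+\tfrac32e^{-K/2}.
\end{equation}
This contradicts \eqref{e:low} when $K$ is large and $\delta$ is small.
\end{proof}

\section{Proof of the Main Theorems}\label{s:proof}

All three statements are trivial when $m>m_*$, so we assume that $m\leq m_*$.

\begin{proof}[Proof of Theorem \ref{t:main}]
In this proof constants may depend on $\eta$. Let $t_0$ be given by Proposition \ref{p:merge}, write $x_i=x_i(t_0)$, and set $\varepsilon=m_*/d$. By enlarging $\mathcal{C}$, we may assume that $\varepsilon$ is as small as needed. Put
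\begin{equation}
r=\varepsilon^{1/30}d,
\end{equation}
so that $m_*\ll r\ll d$, and define $t$ by $m_*e^{t/2}=r$. Then $t_0+L\leq t\leq T$, the upper bound being Proposition \ref{p:merge}. Lemma \ref{l:sphere} provides admissible times $t_i\in(t-L,t)$. The radii $r_i=r_i(t_i)$ of the leaves $S_i=S_i(t_i)$ are comparable to $r$. Let $S=\cup S_i$, with exterior $\Omega$.

Take $\delta=C_0(m_*/r)^{1/5}$, with $C_0$ so large that $r_i\geq m_*\delta^{-5}$ for all $i$, and let $G=G_\delta$. Lemma \ref{l:round} gives balls $B_i=B(y_i,r_i)$ and functions $n_i$, $a_i$. By \eqref{e:drift} we have $|y_i-x_i|\leq Cr$. In particular, the balls are at distance at least $d/2$ from one another. With $\mu_i$ as in Corollary \ref{c:var}, define
\begin{equation}
Z=\sum_i\frac{\mu_i}{4\pi r_i^2}X_{B_i},\qquad\mathcal{P}=\sum_i\frac{\mu_i^2}{r_i}+2\sum_{i<j}\frac{\mu_i\mu_j}{|y_i-y_j|},\qquad\theta=\delta^{3/8}+\frac{r^2}{d^2}.
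\end{equation}
Then $\dv Z\geq0$, $|Z|\leq Cm_*/r^2$, and $\mathcal{P}\leq Cm_*^2/r$. Outside the balls, $Z$ is the field of charges $\mu_i$ spread uniformly over the spheres $\partial B_i$. By Newton's theorem, the squared $L^2(\R^3)$ norm of that field is $\mathcal{P}/4\pi$. Hence
\begin{equation}\label{e:Z}
\int_{\R^3\setminus\cup B_i}|Z|^2dz\leq\frac{\mathcal{P}}{4\pi}.
\end{equation}

Let $f$ be a test function and write $\D=\D(f)$. We first express the boundary term of \eqref{e:lin} as a flux of $Z$. By Lemma \ref{l:round} (3), on $S_i\cap G$ we have $|X_{B_j}|\circ U\leq C(r^2d^{-2}+|1-a_i|)$ for $j\neq i$. Therefore
\begin{equation}
\sum_i\mu_i\fint_{S_i}f\,dA\leq\int_{S\cap G}f\,g_0(\widetilde Z,\nu_0)\,dA_0+Cm_*\sum_i\fint_{S_i}\Big(|1-a_i|+\frac{r^2}{d^2}\Big)f\,dA .
\end{equation}
Apply Corollary \ref{c:trace} with $b=|1-a_i|/3$ and with $b=1$. By Lemma \ref{l:round} (2) and $m_*/r\leq\delta$, the last term is at most
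\begin{equation}\label{e:err}
C\theta\,m_*\sqrt{\frac{\D}{r}}+C\delta\,\frac{m_*^2}{r}.
\end{equation}

Next we estimate the flux. The divergence theorem for $g_0$ on $\Omega\cap G$, together with $f\dv_0\widetilde Z\geq0$, gives
\begin{equation}\label{e:div}
\int_{S\cap G}f\,g_0(\widetilde Z,\nu_0)\,dA_0\leq(1+C\delta)\sqrt{\D}\,\Big(\int_{\Omega\cap G}|\widetilde Z|_0^2\,dV_0\Big)^{1/2}+C|\Gamma|\frac{m_*}{r^2}.
\end{equation}
The last term is at most $C\delta m_*^2/r$, by \eqref{e:good} and the choice of $\delta$. The multiplicity of $U$ on $\Omega\cap G$ is $n-\sum n_i$ almost everywhere. By \eqref{e:good} and Lemma \ref{l:round} (1), it differs from the indicator function of $\R^3\setminus\cup B_i$ by at most $C\delta^{1/2}r^3$ in $L^1$. Thus \eqref{e:Z} yields
\begin{equation}\label{e:Z2}
\int_{\Omega\cap G}|\widetilde Z|_0^2\,dV_0\leq\frac{\mathcal{P}}{4\pi}+C\delta^{1/2}\frac{m_*^2}{r}.
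\end{equation}

Combining \eqref{e:err}, \eqref{e:div}, and \eqref{e:Z2}, we find
\begin{equation}
\sum_i\mu_i\fint_{S_i}f\,dA\leq\beta\sqrt{\D}+C\theta\frac{m_*^2}{r},\qquad\text{where}\quad\beta^2=\frac{\mathcal{P}}{4\pi}+C\theta\frac{m_*^2}{r}.
\end{equation}
Since $\frac{\D}{2\pi}-2\beta\sqrt{\D}\geq-2\pi\beta^2$, Corollary \ref{c:var} implies
\begin{equation}
m\geq\sum_i\Big(\mu_i-\frac{\mu_i^2}{2r_i}\Big)-\sum_{i<j}\frac{\mu_i\mu_j}{|y_i-y_j|}-C\theta\frac{m_*^2}{r}.
\end{equation}
The self-energy now cancels the surplus in $\mu_i=m_i+m_i^2/2r_i$. More precisely,
\begin{equation}
\mu_i-\frac{\mu_i^2}{2r_i}=m_i+O\Big(\frac{m_*^3}{r^2}\Big),\qquad\frac{\mu_i\mu_j}{|y_i-y_j|}=\frac{m_im_j}{d_{ij}}+O\Big(\frac{m_*^2r}{d^2}+\frac{m_*^3}{r^2}\Big),
\end{equation}
and both errors are $O(\theta m_*^2/r)$. Finally, $m_*/r=\varepsilon^{29/30}$ gives $\delta^{3/8}\leq C\varepsilon^{87/1200}$, while $r^2/d^2=\varepsilon^{80/1200}$. Hence $\theta\leq C\varepsilon^{1/15}$ and $\theta m_*^2/r\leq C\varepsilon^{1/30}m_*^2/d$, which proves \eqref{e:main}.
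\end{proof}

\begin{proof}[Proof of Theorem \ref{t:coarse}]
Let $J$ be the set of $i$ with $r_i(T)\geq2e^{L/2}m$. For $i\notin J$ we have $m_i\leq Ce^{-T/2}m_*$, and we take $t_i=0$. For $i\in J$, Lemma \ref{l:sphere} gives an admissible $t_i>T-L$, so that $r_i\geq cm_ie^{T/2}$ and $r_i\geq m$. Note that $m_i\leq\mu_i\leq2m_i$. By Corollary \ref{c:trace} with $b=1$, every test function satisfies
\begin{align}
\begin{split}
\sum_{i\in J}\mu_i\fint_{S_i}f\,dA&\leq C\sqrt{\D(f)}\sum_{i\in J}\frac{m_i}{\sqrt{r_i}}+C\sum_{i\in J}\frac{m_i\,m}{r_i}\\
&\leq C\big(\D(f)\,Nm_*e^{-T/2}\big)^{1/2}+CNm_*e^{-T/2}.
\end{split}
\end{align}
Corollary \ref{c:var} then gives $m\geq\sum_{i\in J}m_i-CNm_*e^{-T/2}$. The omitted masses add up to at most $CNm_*e^{-T/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dist}]
We bound the speed of the flow by an argument of Xu \cite{Xu}. Fix $t\geq0$, let $K_s$ be the set of points at distance greater than $s$ from $E(t)\cup\partial M$, and put $V(s)=\Vol(E(t+1)\cap K_s)$. For almost every $s>0$, the frontier of $K_s$ meets $\overline{E(t+1)}$ in area $-V'(s)$. Since $S(t)\cap K_s=\emptyset$, Lemma \ref{l:flux} gives $|S(t+1)\cap K_s|\leq-eV'(s)$. Hence
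\begin{equation}
V^{2/3}\leq-(1+e)I\,V',\qquad\qquad V(0)^{2/3}\leq CIe^tm_*^2 .
\end{equation}
It follows that $V(s)=0$ for $s\geq CI^{3/2}e^{t/2}m_*$. Summing over integer times, we conclude that
\begin{equation}\label{e:speed}
E(t)\subset\big\{p\mid\mathrm{dist}(p,\partial M)\leq CI^{3/2}e^{t/2}m_*\big\}.
\end{equation}
No merger can occur while this radius is less than $\ell/2$. Thus $e^{-T/2}\leq CI^{3/2}m_*/\ell$, and Theorem \ref{t:coarse} finishes the proof.
\end{proof}

\appendix

\section{The Brill-Lindquist Metrics}\label{s:app}

Here we justify Remark \ref{r:sharp}. Fix $\alpha_i>0$ and distinct points $p_i\in\R^3$. For large $\lambda$, let $g$ be $\psi^4$ times the Euclidean metric, where
\begin{equation}
\psi=1+\sum_{i=1}^N\frac{\alpha_i}{2|x-\lambda p_i|}.
\end{equation}
This metric is scalar flat with mass $m=\sum\alpha_i$. Its outermost minimal surface has $N$ components, close to the spheres $|x-\lambda p_i|=\alpha_i/2$; see \cite{BL,CM}. At bounded distance from $\lambda p_i$,
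\begin{equation}
\psi=c_i+\frac{\alpha_i}{2|x-\lambda p_i|}+O(\lambda^{-2}),\qquad c_i=1+\sum_{j\neq i}\frac{\alpha_j}{2\lambda|p_i-p_j|}.
\end{equation}
The first two terms define a Schwarzschild metric of mass $c_i\alpha_i$. Hence $m_i=c_i\alpha_i+O(\lambda^{-2})$, and
\begin{equation}\label{e:BL}
m=\sum_im_i-\sum_{i<j}\frac{m_im_j}{\lambda|p_i-p_j|}+O(\lambda^{-2}).
\end{equation}

It remains to identify the positions. A function $h$ is $g$-harmonic exactly when $\psi h$ is harmonic for the Euclidean metric. In particular, $1-\psi^{-1}$ and
\begin{equation}
h^k=x^k-\sum_j\frac{\alpha_j(x^k-\lambda p_j^k)}{2\psi\,|x-\lambda p_j|}
\end{equation}
are $g$-harmonic. Uniformly in $\lambda$, the difference $h^k-x^k$ is bounded, $\partial_\nu h^k$ is bounded on the horizons, and $\partial_\nu(1-\psi^{-1})\leq-c<0$ there. Using a multiple of $1-\psi^{-1}$ as a barrier for the Neumann problem, we see that $u^k-x^k=O(1)$ for a suitable choice of the additive constant in $u^k$. The exterior regions are uniformly bi-Lipschitz to Euclidean domains, so \eqref{e:speed} keeps $E(t_0)$ within bounded distance of the horizons. Therefore $x_i(t_0)=\lambda p_i+O(1)$, and \eqref{e:BL} becomes
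\begin{equation}
m=\sum_im_i-\sum_{i<j}\frac{m_im_j}{d_{ij}}+O(d^{-2}).
\end{equation}

\begin{thebibliography}{99}

\bibitem{ABKK} B. Allen, E. Bryden, D. Kazaras, and M. Khuri, \textit{Proof of the spacetime Penrose inequality with suboptimal constant in the asymptotically flat and asymptotically hyperboloidal regimes}, arXiv preprint, April 2025.

\bibitem{Bar} C. B\"ar, \textit{Lower eigenvalue estimates for Dirac operators}, Math. Ann. \textbf{293} (1992), 39--46.

\bibitem{BC} R. Bartnik and P. Chru\'sciel, \textit{Boundary value problems for Dirac-type equations}, J. Reine Angew. Math. \textbf{579} (2005), 13--73.

\bibitem{BiZhu} Y. Bi and J. Zhu, \textit{Riemannian Penrose inequality in all dimensions}, arXiv:2605.00680.

\bibitem{Bray} H. Bray, \textit{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001), 177--267.

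\bibitem{BKKS} H. Bray, D. Kazaras, M. Khuri, and D. Stern, \textit{Harmonic functions and the mass of 3-dimensional asymptotically flat Riemannian manifolds}, J. Geom. Anal. \textbf{32} (2022), Paper No. 184.

\bibitem{BrayLee} H. Bray and D. Lee, \textit{On the Riemannian Penrose inequality in dimensions less than eight}, Duke Math. J. \textbf{148} (2009), 81--106.

\bibitem{BL} D. Brill and R. Lindquist, \textit{Interaction energy in geometrostatics}, Phys. Rev. \textbf{131} (1963), 471--476.

\bibitem{CM} P. Chru\'sciel and R. Mazzeo, \textit{On `many-black-hole' vacuum spacetimes}, Classical Quantum Gravity \textbf{20} (2003), 729--754.

\bibitem{DS} C. Dong and A. Song, \textit{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. \textbf{239} (2025), 287--319.

\bibitem{FMP} N. Fusco, F. Maggi, and A. Pratelli, \textit{The sharp quantitative isoperimetric inequality}, Ann. of Math. \textbf{168} (2008), 941--980.

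\bibitem{Gibbons} G. Gibbons, \textit{The isoperimetric and Bogomolny inequalities for black holes}, in Global Riemannian Geometry, Ellis Horwood, 1984.

\bibitem{Herzlich} M. Herzlich, \textit{A Penrose-like inequality for the mass of Riemannian asymptotically flat manifolds}, Comm. Math. Phys. \textbf{188} (1997), 121--133.

\bibitem{HI} G. Huisken and T. Ilmanen, \textit{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{Mars} M. Mars, \textit{Present status of the Penrose inequality}, Classical Quantum Gravity \textbf{26} (2009), 193001.

\bibitem{Miao} P. Miao, \textit{Mass, capacitary functions, and the mass-to-capacity ratio}, arXiv:2207.03467.

\bibitem{OpenAI} OpenAI, \textit{The spacetime Penrose inequality and enclosing area}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Penrose} R. Penrose, \textit{Naked singularities}, Ann. New York Acad. Sci. \textbf{224} (1973), 125--134.

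\bibitem{Shi} Y. Shi, \textit{The isoperimetric inequality on asymptotically flat manifolds with nonnegative scalar curvature}, Int. Math. Res. Not. (2016), 7038--7050.

\bibitem{WY} G. Weinstein and S. Yamada, \textit{On a Penrose inequality with charge}, Comm. Math. Phys. \textbf{257} (2005), 703--723.

\bibitem{Xu} K. Xu, \textit{Isoperimetry and the properness of weak inverse mean curvature flow}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\end{thebibliography}

\end{document}
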